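# The bounded cohomology of a lattice is infinite-dimensional in degree twice the rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a semisimple group of rank $r$ over one or several local fields. Monod proved that below degree $2r$ the real bounded cohomology of an irreducible lattice in $G$ comes entirely from $G$. We show that this bound is sharp for every lattice $\Gamma$: the space $H_b^{2r}(\Gamma;\mathbb R)$ has the dimension of the continuum. In particular $H_b^{2n-2}(\mathrm{SL}_n(\mathbb Z);\mathbb R)$ is infinite-dimensional. We also show that Monod's vanishing theorem for unitary coefficients is sharp for every $G$. The classes are obtained by counting, with signs, the crossings of maximal flats with a transversal.

## 1. Introduction

Throughout, $G=G_1\times\dots\times G_m$ with $G_i=\mathbf G_i(k_i)$. Each $k_i$ is a local field, Archimedean or not and of any characteristic. Each $\mathbf G_i$ is a connected, simply connected, almost $k_i$-simple group of $k_i$-rank $r_i\ge1$. We put $r=\sum r_i$ and let $\Gamma<G$ be a lattice.

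### Previous results

For lattices in Lie groups of rank one, $H_b^2(\Gamma;\mathbb R)$ is infinite-dimensional. This goes back to Brooks's counting quasimorphisms [Br]; see [BG, EF, Fu]. Monod and Shalom [MS] showed that $H_b^2(\Gamma;\ell^2\Gamma)\neq0$ as well.

In higher rank the known theorems point the other way. Burger and Monod [BM] proved that the comparison map $H_b^2(\Gamma;\mathbb R)\to H^2(\Gamma;\mathbb R)$ is injective for irreducible lattices. The strongest general results are due to Monod [Mo2, Theorem 1.2 and Corollary 1.4]. For all $q<2r$:

* $H^q_{cb}(G;V)=0$ for every unitary representation $V$ in which no $G_i$ fixes a nonzero vector;
* restriction $H^q_{cb}(G;\mathbb R)\to H^q_b(\Gamma;\mathbb R)$ is an isomorphism if $\Gamma$ is irreducible.

Monod later showed that $H^q_{cb}(G;\mathbb R)=0$ for all $q>0$ over a non-Archimedean field [Mo3]. For real groups, finite-dimensionality of $H^q_b(\Gamma;\mathbb R)$ in low degrees is the subject of a recent question of Carrasco and Rodriguez-Hertz [CR].

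These results leave open whether $2r$ is the true threshold, and whether a lattice in a simple group of higher rank has infinite-dimensional bounded cohomology in any degree. The classes known to be nonzero for such lattices either come from $G$, as in [Gro], or lift ordinary classes, as in [LS, LW]. These constructions give only finitely many independent classes in each degree. I know of no such lattice for which infinite-dimensionality had been proved in any degree.

### New results

Write $\overline H_b^q$ for the quotient of $H_b^q$ by the classes of seminorm zero.

**Theorem A.** *For every lattice $\Gamma<G$, the spaces $H_b^{2r}(\Gamma;\mathbb R)$ and $\overline H_b^{2r}(\Gamma;\mathbb R)$ have dimension $2^{\aleph_0}$. The restriction map $H^{2r}_{cb}(G;\mathbb R)\to H^{2r}_b(\Gamma;\mathbb R)$ has infinite-dimensional cokernel.*

The lattice need not be cocompact, arithmetic or irreducible.

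**Corollary B.** *Let $\Gamma$ be a lattice in a connected semisimple Lie group with finite centre and real rank $r\ge1$. Then the comparison map $H_b^{2r}(\Gamma;\mathbb R)\to H^{2r}(\Gamma;\mathbb R)$ has infinite-dimensional kernel.*

For example, $H^q_b(\mathrm{SL}_3(\mathbb Z);\mathbb R)$ is known to vanish for $q=1,2,3$ (see [CR, §1.2]), and by Theorem A it has dimension $2^{\aleph_0}$ for $q=4$. For a lattice in $\mathrm{SL}_n(\mathbb Q_p)$, Theorem A and [Mo2, Mo3] show that the first positive degree with nonzero real bounded cohomology is exactly $2n-2$.

**Theorem C.**

1. *For $1<p<\infty$, the spaces $H^{2r}_{cb}(G;L^p(G))$ and $H^{2r}_b(\Gamma;\ell^p\Gamma)$ are infinite-dimensional.*
2. *We have $H^{2r}_{cb}(G;\pi)\ne0$ for all $\pi$ in a set of irreducible unitary representations of positive Plancherel measure.*

### The method

A related argument is Shi Wang's proof [W], building on Avramidi and Nguyễn-Phan [AN], that the comparison map is not *surjective* for certain cocompact lattices in $\mathrm{SL}_n(\mathbb R)$. That proof has two parts. A class is detected by a signed count of the crossings of a maximal flat with a transversal, after making sure that the extra crossings cannot cancel a chosen one. The transversal splits off a line, and so its class is invisible to bounded cohomology.

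Our construction of bounded classes resembles both parts, and takes from the first the idea of controlling the extra crossings. We count the crossings of a finite configuration of flats with a small weighted transversal and all its $\Gamma$-translates. If the configuration splits off a line, crossings can recur forever along that line. We therefore choose weights that cancel on every such configuration (§4). The main estimate shows that this is enough: the count then converges and is uniformly bounded (§5). To prove nonvanishing we isolate one crossing (§6). Wang controls the extra crossings by passing to congruence covers. We move the transversal instead, so that $\Gamma$ stays fixed.

The passage from counts to cohomology (§3) uses the doubled Tits building of [Mo2]. Our cancellation condition is Ree's shuffle criterion for Lie elements, in the form for hyperplane arrangements found in [AM]. For $\mathrm{GL}_n$ it is related to the indecomposables of the double Steinberg module studied in [CRR]. We prove what we need of these.

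## 2. Notation

We use standard structure theory [Bo, Ma] and standard facts on buildings [AB].

Choose in each $\mathbf G_i$ a maximal split torus $\mathbf S_i$ and a minimal parabolic $k_i$-subgroup containing it. Taking points and products gives a minimal parabolic $P<G$, the centralizer $Z<P$ of the tori, and the Weyl group $W$. Let $S$ be the set of $r$ simple reflections, identified with the simple roots. Let $w_0$ be the longest element of $W$, and let $P_I$ be the standard parabolic of type $I\subset S$.

Fix $\varpi_i\in k_i$ with $0<|\varpi_i|<1$. Let $A_i\cong\mathbb Z^{r_i}$ be the group of values at $\varpi_i$ of the cocharacters of $\mathbf S_i$. Then $A=\prod A_i\cong\mathbb Z^r$ is a discrete cocompact subgroup of $Z$. Write $|a|$ for the Euclidean norm on $A\subset\mathbb R^r$.

Let $B=G/P$ be the space of chambers. The set $\Omega\subset B^2$ of opposite pairs is the open, conull $G$-orbit of $o=(P,w_0P)$, and $\Omega\cong G/Z$. One can think of $\Omega$ as the space of maximal flats with a chosen chamber at infinity. The group $W$ acts freely on $\Omega$ on the right by $(go)w=gwo$, and this action commutes with $G$. All these spaces are products over $i$, and a subscript $i$ denotes the $i$-th component.

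Give each $B_i$ the metric of a projective embedding and each $G_i$ the metric of a matrix embedding. Give products the maximum metric. Analytic maps are then Lipschitz on compact sets. The function
$$\ell(g)=\max_i\log\max(\|g_i\|,\|g_i^{-1}\|)$$
is continuous, proper and subadditive, and $\ell(a)\asymp|a|$ on $A$. The letters $c,C$ denote positive constants that may change from line to line. We will use two elementary facts.

**(F1)** For compact $K\subset G$, all $\omega\in B^2$ and $0<\delta<1$,
$$\operatorname{vol}\{h\in K: d(ho,\omega)\le\delta\}\le C_K\,\delta .$$
This holds because $h\mapsto ho$ is a submersion onto a manifold of positive dimension. The same is true in each $G_i$.

**(F2)** For compact $Q\subset\Omega$ there is a compact $K\subset G$ with $\{h:ho\in Q\}\subset KA$. Hence
$$\{h\in G: hgo\in Q\}\subset\bigcup_{a\in A}Kag^{-1}\qquad(g\in G).$$
Each piece $Kag^{-1}$ has volume $\operatorname{vol}K$ and meets each coset $\Gamma g'$ in at most $\#(\Gamma\cap KK^{-1})$ points. For fixed $g$ and $R\ge1$, only the $O(R^r)$ pieces with $|a|\le CR$ can meet $\{\ell\le R\}$.

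## 3. From symbols to bounded classes

A *coefficient module* is the dual of a separable Banach space with a continuous isometric action. Morphisms are weak\*-continuous equivariant operators. We use the following results from [Mo1].

* **(B1)** [§§7.5, 8.2] The Banach complexes $L^\infty_{w*}(G^{\bullet+1},E)^G$ compute $H^\bullet_{cb}(G;E)$ with its seminorm. A short exact sequence of coefficient modules gives a short exact sequence of these complexes, and hence a natural long exact sequence.
* **(B2)** [§10.1] For a closed subgroup $H<G$ and a coefficient $H$-module $E$, there is an isometric isomorphism $H^\bullet_{cb}(H;E)\cong H^\bullet_{cb}(G;L^\infty_{w*}(G,E)^H)$. If $E$ is a $G$-module, the induced module is $L^\infty_{w*}(G/H,E)$, and restriction corresponds to the inclusion of the constants.
* **(B3)** [8.5.3] If $N\triangleleft H$ is closed and amenable, then $H^\bullet_{cb}(H;E)\cong H^\bullet_{cb}(H/N;E^N)$.

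Call $E$ a *Mautner module* if no nontrivial element of any $A_i$ fixes a nonzero vector. The spaces $L^p(G)$ with $1<p<\infty$ are Mautner modules. By the Howe–Moore theorem [HM], so is every separable unitary representation in which no $G_i$ fixes a nonzero vector.

Put $n=2r$ and consider the spherical building of $G\times G$. Let $X_q$ be its set of simplices with $q$ vertices. Thus $X_0$ is a point, $X_n=B^2$, and each $X_q$ is a finite union of spaces $G/P_I\times G/P_J$. Order the types of vertices, and let $(C_q,\partial)$ be the augmented real chain complex with bases $X_q$. Put $\mathrm{St}=\ker(\partial|_{C_n})$. The fundamental cycle of the standard apartment is
$$z_0=\sum_{w,w'\in W}\operatorname{sgn}(w)\operatorname{sgn}(w')\,(wP,w'P)\in\mathrm{St}.$$
The group $G$ always acts diagonally.

The next lemma is an equivariant form of the Solomon–Tits theorem.

**Lemma 3.1.** *For each chamber $\zeta\in X_n$ there are linear maps $\mathsf h_\zeta:C_q\to C_{q+1}$, $0\le q<n$, with the following properties.*

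1. *$\partial\mathsf h_\zeta+\mathsf h_\zeta\partial=1$ on $C_q$ for $q<n$.*
2. *$\mathsf h_{x\zeta}\,x=x\,\mathsf h_\zeta$ for all $x\in G\times G$.*
3. *$\mathsf h_\zeta$ preserves the chains of each apartment containing $\zeta$.*

*Proof.* For a simplex $\sigma$, let $\xi(\sigma)$ be the unique chamber containing $\sigma$ that is nearest to $\zeta$. It lies in every apartment containing $\zeta$ and $\sigma$. The simplices with $\xi(\sigma)=\xi$ are the faces of $\xi$ whose type contains $D(\xi)$, the right descent set of the Weyl distance from $\zeta$ to $\xi$. In particular, if $\sigma$ is not a chamber, then $D(\xi(\sigma))$ omits some type.

For such $\sigma$, let $v$ be the vertex of $\xi(\sigma)$ of the first omitted type. Let $\kappa\sigma$ be the oriented cone $v*\sigma$, which is zero if $v\in\sigma$.

Write $\partial=\partial_0+\partial_1$, where $\partial_0$ keeps the faces with the same $\xi(\cdot)$. Then $\partial_1$ strictly decreases the distance from $\zeta$ to $\xi(\cdot)$. The cone identity gives $\partial_0\kappa+\kappa\partial_0=1$ in degrees below $n$. In these degrees $\nu=1-\partial\kappa-\kappa\partial$ therefore strictly decreases that distance, so it is nilpotent. It also commutes with $\partial$. Take $\mathsf h_\zeta=\kappa(1-\nu)^{-1}$. Property 1 follows, and properties 2 and 3 are inherited from $\kappa$. ∎

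Thus $\mathsf p_\zeta=1-\mathsf h_\zeta\partial$ is a projection of $C_n$ onto $\mathrm{St}$. By property 3, it sends a chamber $\xi$ to a multiple of the fundamental cycle of an apartment through $\zeta$ and $\xi$. The multiples are bounded, since $G\times G$ has finitely many orbits on pairs of simplices. In particular the cycles $xz_0$, $x\in G\times G$, span $\mathrm{St}$.

**Definition.** A *symbol* with values in a coefficient $G$-module $E$ is a $G$-equivariant linear map $\lambda:\mathrm{St}\to E$ such that $x\mapsto\lambda(xz_0)$ is bounded and weak\*-Borel on $G\times G$.

**Proposition 3.2.** *A symbol $\lambda$ determines a class $[\lambda]\in H^{2r}_{cb}(G;E)$, linearly in $\lambda$ and naturally in $E$. If $E$ is a Mautner module, then the seminorm on $H^{2r}_{cb}(G;E)$ is a norm, and $[\lambda]=0$ implies $\lambda(xz_0)=0$ for almost every $x\in G\times G$.*

*Proof.* We extend functions on $X_q$ linearly to $C_q$. Put $\mathcal L^q=L^\infty_{w*}(X_q,E)$ and $\partial^*\phi=\phi\circ\partial$.

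*An exact sequence.* There are finitely many $(G\times G)$-orbits of pairs $(\zeta,\sigma)$. On the orbit of $(\zeta_0,\sigma_0)$ we have
$$\phi(\mathsf h_{x\zeta_0}x\sigma_0)=\sum_j c_j\,\phi(x\tau_j),\qquad\text{where }\ \mathsf h_{\zeta_0}\sigma_0=\sum_j c_j\tau_j .$$
Using Borel sections of the orbit maps, we see that $(\zeta,\sigma)\mapsto\phi(\mathsf h_\zeta\sigma)$ is bounded and Borel whenever $\phi$ is.

For each type of $\sigma$, one orbit is conull. So the formula also shows that the a.e. class of this function depends only on the a.e. class of $\phi$. Integrating $\zeta$ against a quasi-invariant probability measure gives bounded operators
$$\mathsf H:\mathcal L^{q+1}\to\mathcal L^q,\qquad(\mathsf H\phi)(\sigma)=\int\phi(\mathsf h_\zeta\sigma)\,d\zeta .$$
They satisfy $\mathsf H\partial^*+\partial^*\mathsf H=1$ on $\mathcal L^q$ for $q<n$.

It follows that $\partial^*\mathcal L^{n-1}=\ker(1-\partial^*\mathsf H)$ is norm closed in $\mathcal L^n$. By the closed range theorem it is weak\* closed. With $\mathcal S=\mathcal L^n/\partial^*\mathcal L^{n-1}$ we obtain an exact sequence of coefficient modules
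$$0\to E\to\mathcal L^1\to\dots\to\mathcal L^n\to\mathcal S\to0 .$$
Split it into $n$ short exact sequences and compose the connecting maps. This gives a natural map
$$\tau:\mathcal S^G\to H^n_{cb}(G;E).$$

*The class of a symbol.* The function $\Phi_\zeta=\lambda\circ\mathsf p_\zeta$ on $X_n$ is bounded and Borel. Since $\mathsf p_\zeta\mathsf p_{\zeta'}=\mathsf p_{\zeta'}$, we have
$$\Phi_\zeta-\Phi_{\zeta'}=\Phi_\zeta\circ(1-\mathsf p_{\zeta'})=\partial^*(\Phi_\zeta\circ\mathsf h_{\zeta'}).$$
So the image of $\Phi_\zeta$ in $\mathcal S$ does not depend on $\zeta$. It is $G$-invariant because $g\Phi_\zeta=\Phi_{g\zeta}$. Let $[\lambda]$ be its image under $\tau$.

*Mautner modules.* Let $q\ge1$. Each part $G/P_I\times G/P_J$ of $X_q$ has a conull $G$-orbit, with stabilizer $H=P_I\cap w_0P_Jw_0^{-1}\supset Z$. At least one of these two parabolics is proper. Let $N$ be the intersection of its solvable radical with $H$. Then $N$ is closed, amenable and normal in $H$, and it contains a nontrivial element of some $A_i$. Hence $E^N=0$, and (B2) and (B3) give $H^\bullet_{cb}(G;\mathcal L^q)=0$.

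All the connecting maps are therefore bijective. Their inverses are bounded, because by the open mapping theorem a cocycle in an acyclic Banach complex has a primitive of comparable norm. So $\tau$ is an isomorphism of seminormed spaces, and its source is a normed space.

Finally, if $[\lambda]=0$, then $\Phi_\zeta=\partial^*\psi$ almost everywhere for some $\psi$. For almost every $x$ we get
$$\lambda(xz_0)=\Phi_\zeta(xz_0)=\psi(\partial xz_0)=0.\qquad∎$$

## 4. Weights that cancel on configurations with a line factor

For $I\subset S$, let $W^I$ be the set of $u\in W$ that have minimal length in $W_Iu$. Call $f:\Omega\to\mathbb R$ *balanced* if
$$\sum_{u\in W^I}f(\omega u)=0\qquad\text{for all }\omega\in\Omega\text{ and all }I\subsetneq S .$$
The $G$-translates of a balanced function are balanced. In rank one the condition says $f(\xi,\xi')=-f(\xi',\xi)$. We extend $f$ by zero to $B^2$, and then linearly to $C_n$.

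**Lemma 4.1.** *There is a nonzero function $\theta:W\to\{0,\pm1\}$ such that, for every $\varphi:\Omega\to\mathbb R$, the function*
$$(\Theta\varphi)(\omega)=\sum_{w\in W}\theta(w)\,\varphi(\omega w^{-1})$$
*is balanced.*

*Proof.* Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $\mathfrak c\subset\mathbb R^r$ the positive Weyl chamber. Fix a large number $M$. For $e\in\{\pm1\}^r$, let $p_e$ be the point with $\alpha_j(p_e)=e_jM^j$ for all $j$.

If $\beta=\sum m_j\alpha_j$ is a positive root, then $\beta(p_e)$ has sign $e_j$, where $j$ is the largest index with $m_j\neq0$. So the points $p_e$ lie in $2^r$ distinct open chambers $w_e\mathfrak c$. Put $\theta(w_e)=e_1\cdots e_r$, and put $\theta=0$ elsewhere.

Let $v\in W$ and $I\subsetneq S$. The chambers $vu\mathfrak c$ with $u\in W^I$ are exactly those on which the roots $v\alpha$, $\alpha\in I$, are positive. For the points $p_e$, each of these $|I|<r$ conditions involves only one coordinate of $e$. Some coordinate is therefore unconstrained, and changing its sign shows that $\sum_{u\in W^I}\theta(vu)=0$. Substituting $w=vu$ gives
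$$\sum_{u\in W^I}(\Theta\varphi)(\omega u)=\sum_{v\in W}\varphi(\omega v^{-1})\sum_{u\in W^I}\theta(vu)=0.\qquad∎$$

A *cycle on $B$* is a finitely supported function $z:B\to\mathbb R$ whose sum over the chambers containing any given panel is zero.

**Lemma 4.2.** *Let $T=\chi(k_i^\times)$, where $\chi$ is a nontrivial cocharacter of some $\mathbf S_i$. Let $z,z'$ be cycles on $B$ supported on $T$-fixed chambers. Then every balanced $f$ satisfies*
$$\sum_{(\xi,\xi')\in\Omega}z(\xi)\,z'(\xi')\,f(\xi,\xi')=0 .$$

*Proof.* After translating by a representative of an element of $W$, we may assume that $\chi$ is dominant. The centralizer $L$ of $T$ in $G$ is then the standard Levi subgroup of some $P_I$ with $I\ne S$.

We use the following observation three times. Suppose that a subgroup $N$ is normalized by $T$ and acts freely on the orbit of a $T$-fixed chamber $\xi$. Then the $T$-fixed chambers in $N\xi$ are exactly those of $(N\cap L)\xi$.

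First apply this to the Bruhat cells. It gives $B^T=\bigsqcup_{u\in W^I}LuP/P$. The union is disjoint because the double cosets $P_IuP$ are distinct.

Next apply it to the chambers opposite $uP$, on which the unipotent radical of $uPu^{-1}$ acts simply transitively. It shows that every $T$-fixed point of $\Omega$ has the form
$$(luP,\,luw_0P)=(lo)u$$
for unique $lZ\in L/Z$ and $u\in W^I$.

For the third application, let $1\ne u\in W^I$, and write $u=u's$ with $s\in S$ and $u'$ shorter than $u$. Then $u'\in W^I$, so the reflection $uu'^{-1}$ is not in $W_I$. The two root groups of this reflection therefore meet $L$ trivially. The chambers $uP$ and $u'P$ are adjacent across its wall. One of the root groups fixes $uP$ and acts simply transitively on the other chambers containing the common panel. So $uP$ and $u'P$ are the only $T$-fixed chambers containing this panel.

The same holds for $uw_0P$ and $u'w_0P$, which are adjacent across the same wall. It also holds after translation by any $l\in L$. The cycle condition and induction on length now give
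$$z(luP)=\operatorname{sgn}(u)\,z(lP),\qquad z'(luw_0P)=\operatorname{sgn}(u)\,z'(lw_0P).$$
The two signs cancel, so the sum in the statement equals
$$\sum_{lZ\in L/Z}z(lP)\,z'(lw_0P)\sum_{u\in W^I}f\big((lo)u\big)=0.\qquad∎$$

## 5. The count is bounded

We first compactify the space of pairs of apartments. Let $Y$ be the set of pairs $y=(\phi,\phi')$ of maps $W\to B$ with the following property: for all $w\in W$ and $s\in S$, the chambers $\phi(w)$ and $\phi(ws)$ have the same image in $G/P_{\{s\}}$, and likewise for $\phi'$. Put
$$z_y=\sum_{w,w'}\operatorname{sgn}(w)\operatorname{sgn}(w')\,(\phi(w),\phi'(w'))\in C_n .$$
This is the tensor product of two cycles on $B$. We have $z_{gy}=gz_y$, and every $xz_0$ is of the form $z_y$.

The space $Y$ is a product $\prod Y_i$. Here $Y_i$ is the set of $k_i$-points of a closed $\mathbf G_i$-invariant subvariety of a power of the $i$-th flag variety. Let $Y^0\subset Y$ be the set of points fixed by the image of a nontrivial cocharacter of some $\mathbf S_i$. It is nonempty. By Lemma 4.2,
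$$f(z_y)=0\qquad\text{for all balanced }f\text{ and all }y\in Y^0. \tag{5.1}$$

We need the Łojasiewicz inequality. It is due to Łojasiewicz [Ło] for Archimedean fields and to Greenberg [Gre, Theorem 1] for non-Archimedean ones.

**(Ł)** *Let $k$ be a local field, and let $F_1,\dots,F_p$ be polynomials on $k^N$ with common zero set $\mathcal Z\subset k^N$. There are $C,\vartheta>0$ such that*
$$\min\big(1,\operatorname{dist}(t,\mathcal Z)\big)\le C\max_j|F_j(t)|^\vartheta$$
*whenever all coordinates of $t$ have absolute value at most $1$.*

The next lemma says that every $A$-orbit in $Y$ is exponentially close to $Y^0$, except near a bounded number of places.

**Lemma 5.1.** *There are $C,\eta>0$ and $N\in\mathbb N$ with the following property. For every $y\in Y$ there are $b_1,\dots,b_N\in\mathbb R^r$ such that*
$$d(ay,Y^0)\le C\sum_{l=1}^Ne^{-\eta|a-b_l|}\qquad\text{for all }a\in A .$$

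*Proof.* Suppose first that $m=1$. Embed $Y$ equivariantly in a projective space, and choose homogeneous coordinates $y_j$ on which $\mathbf S_1$ acts by characters $\chi_j$. Let $\mathcal J$ be the family of sets $J$ of $r+1$ indices for which the $\chi_j$, $j\in J$, are affinely independent. Put
$$D(y)=\max_{J\in\mathcal J}\ \prod_{j\in J}\frac{|y_j|}{\max_l|y_l|}.$$
A cocharacter fixes $y$ exactly when it has the same pairing with all $\chi_j$ for which $y_j\neq0$. Hence $Y^0=\{y\in Y:D(y)=0\}$. In each standard affine chart, apply (Ł) to the equations of $Y$ together with the monomials $\prod_{j\in J}y_j$. This gives
$$d(y,Y^0)\le C\,D(y)^\vartheta\qquad(y\in Y).$$

Now fix $y$, and fix $J\in\mathcal J$ with $y_j\ne0$ for all $j\in J$. The other sets $J$ contribute nothing to $D(ay)$. The functions $a\mapsto\log|\chi_j(a)y_j|$, $j\in J$, extend to affine functions $l_j$ on $\mathbb R^r$. Their linear parts are affinely independent and do not depend on $y$. So the $l_j$ all agree at exactly one point $b_J$, and
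$$\max_{j\in J}l_j(a)-\min_{j\in J}l_j(a)\ge c\,|a-b_J|$$
with $c$ independent of $y$. The term of $J$ in $D(ay)$ is at most $\exp(\min l_j(a)-\max l_j(a))$, and hence at most $e^{-c|a-b_J|}$. This proves the case $m=1$.

In general,
$$d(ay,Y^0)=\min_i d(a_iy_i,Y_i^0)\le\prod_i d(a_iy_i,Y^0_i)^{1/m}.$$
Insert the bound for each factor, use $(\sum t_l)^{1/m}\le\sum t_l^{1/m}$, and expand the product. ∎

A *test function* is a balanced function that is Lipschitz on $B^2$ and has compact support in $\Omega$. Write $\|f\|$ for its supremum norm plus its Lipschitz constant.

**Proposition 5.2.** *Let $Q\subset\Omega$ be compact. There are $C,\eta>0$, and constants $C_y$ for $y\in Y$, such that every test function $f$ supported in $Q$ satisfies*
$$\int_G|f(hz_y)|\,dh+\sum_{\gamma\in\Gamma}|f(\gamma gz_y)|\le C\|f\|, \tag{5.2}$$
$$\sum_{\gamma\in\Gamma,\ \ell(\gamma g)>R}|f(\gamma gz_y)|\le C_y\|f\|\,e^{-\eta R} \tag{5.3}$$
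*for all $y\in Y$, $g\in G$ and $R\ge0$.*

*Proof.* Take $K$ as in (F2). For $k\in K$, the function $y\mapsto f(kz_y)$ is $C\|f\|$-Lipschitz on $Y$. It vanishes on $Y^0$, by (5.1) applied to a translate of $f$. Hence
$$|f(kz_y)|\le C\|f\|\,d(y,Y^0)\qquad(k\in K,\ y\in Y).$$

Fix $y=(\phi,\phi')$. Write those pairs $(\phi(w),\phi'(w'))$ that lie in $\Omega$ as $g_jo$. There are at most $|W|^2$ of them. If $f(hz_y)\ne0$, then $hg_jo\in Q$ for some $j$, so $h=kag_j^{-1}$ with $k\in K$ and $a\in A$. Therefore
$$|f(hz_y)|\le C\|f\|\sum_j\sum_{a\in A}d(ag_j^{-1}y,Y^0)\,\mathbf 1_{Kag_j^{-1}}(h).$$
By Lemma 5.1, $\sum_a d(ay',Y^0)$ is bounded independently of $y'\in Y$. Together with (F2), this gives (5.2).

For (5.3), a piece $Kag_j^{-1}$ can meet $\{\ell>R\}$ only if $|a|\ge cR-C'_y$. Once $y$ is fixed, so are the points $b_l$ that Lemma 5.1 attaches to the $g_j^{-1}y$. The sum over these $a$ is thus exponentially small in $R$, at a rate independent of $y$. ∎

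Let $G$ act on $L^\infty(\Gamma\backslash G)$ by right translation. For a test function $f$ and $z\in\mathrm{St}$, define the count
$$\lambda_f(z)(\Gamma g)=\sum_{\gamma\in\Gamma}f(\gamma gz).$$
By (5.2) and Fubini's theorem, $\lambda_f$ is a symbol with values in $L^\infty(\Gamma\backslash G)$. By (5.3) the series converges locally uniformly in $g$, so each $\lambda_f(z)$ is continuous. Proposition 3.2 and (B2) give classes
$$[\lambda_f]\in H^{2r}_{cb}(G;L^\infty(\Gamma\backslash G))\cong H^{2r}_b(\Gamma;\mathbb R).$$

## 6. Isolating one crossing

For a bump function of radius $\delta$, estimate (5.3) makes the crossings beyond distance $O(\log(1/\delta))$ negligible. We now remove the extra crossings within that distance. Fix a closed ball $Q_0\subset B^2$ about $o$ that is contained in $\Omega$. From now on $\delta$ is smaller than its radius.

**Lemma 6.1.** *Let $\omega_1=o,\omega_2,\dots,\omega_N$ be distinct points of $\Omega$. Let $U\subset G$ be nonempty, open and relatively compact, and let $M>0$. For all sufficiently small $\delta$, there is a nonempty open set of $g\in U$ with the following property: if $\gamma\in\Gamma$ and $j$ satisfy*
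$$\ell(\gamma)\le M\log(1/\delta)\quad\text{and}\quad d(g^{-1}\gamma g\,\omega_j,\,o)\le\delta,$$
*then $\gamma$ is central in $G$ and $j=1$.*

*Proof.* The property is open in $g$, since only finitely many $\gamma$ are involved. We show that the measure of the set of $g\in U$ where it fails tends to $0$ with $\delta$.

Write $\omega_j=g_jo$. Take $K$ as in (F2) for $Q_0$, and put $K(\delta)=\{h\in K:d(ho,o)\le\delta\}$. If the pair $(\gamma,j)$ makes the property fail at $g$, then
$$g^{-1}\gamma g\,g_j=ha,\qquad h\in K(\delta),\quad a\in A,\quad|a|\le C\log(1/\delta). \tag{6.1}$$

*Step 1: large $a$.* Let $\mathcal U$ be the image of $\overline U$ in $\Gamma\backslash G$, and put $b=g_ja^{-1}$. By (6.1), the point $\Gamma g$ lies in
$$F=\{p\in\mathcal U: pb\in pK(\delta)\}.$$
We claim that there are $R_0$ and $C$, independent of $a$ and $\delta$, such that $\operatorname{vol}F\le C\delta$ whenever $|a|\ge R_0$.

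Let $\alpha$ be a root of some $\mathbf G_i$ such that $2\alpha$ is not a root. Its root group is a vector group on which $\mathbf S_i$ acts through $\alpha$. A line in it gives a homomorphism $n_\alpha:k_i\to G$ with
$$a\,n_\alpha(t)\,a^{-1}=n_\alpha(\alpha(a)t).$$
The map $t\mapsto n_\alpha(t)o$ is an injective immersion. Hence $d(hn_\alpha(t)o,ho)\ge c|t|$ for $h\in K$ and $|t|\le1$. These roots span the dual of $\mathbb R^r$ and are stable under negation. So for a given $a$ we can choose one with $|\alpha(a)|\ge e^{c|a|}$. Put
$$\iota(t)=b\,n_\alpha(t)\,b^{-1}=g_j\,n_\alpha\big(\alpha(a)^{-1}t\big)\,g_j^{-1}.$$

Choose a neighbourhood $O$ of $1$ in which no nontrivial element fixes a point of $\mathcal U$. Cover $K$ by finitely many small compact subsets $K'$, and choose a small $\rho>0$, so that
$$h\,n_\alpha(t)\,h'^{-1}\,\iota(t)^{-1}\in O\qquad\text{for }h,h'\in K'\text{ and }|t|\le2\rho .$$
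These choices can be made independently of $a$ and $\delta$, because $|\alpha(a)|\geq1$. It suffices to prove the claim with $K$ replaced by one such $K'$.

Suppose that $p$ and $p\iota(t)$ both lie in $F$, where $|t|\le2\rho$. Then $pb=ph$ and $p\iota(t)b=p\iota(t)h'$ for some $h,h'\in K'(\delta)$. Since $\iota(t)b=bn_\alpha(t)$, we get $p\,hn_\alpha(t)=p\,\iota(t)h'$. The choice of $O$ forces $hn_\alpha(t)=\iota(t)h'$. Therefore
$$c|t|\le d(hn_\alpha(t)o,ho)=d(\iota(t)h'o,ho)\le C\,|\alpha(a)|^{-1}|t|+2\delta .$$
If $R_0$ is large enough, this gives $|t|\le C\delta$.

Since $\iota$ is a homomorphism, it follows that for every $p\in\Gamma\backslash G$ the set $\{t:|t|\le\rho,\ p\iota(t)\in F\}$ has diameter $O(\delta)$. It thus has measure $O(\delta)$. Integrating over $p$, and using that the measure on $\Gamma\backslash G$ is finite and invariant, proves the claim.

The map $U\to\Gamma\backslash G$ has fibres of bounded size. Summing over $j$ and $a$, the failures with $|a|\ge R_0$ have total measure $O(\delta\log^r(1/\delta))$. This tends to $0$.

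*Step 2: bounded $a$.* If $|a|<R_0$, then (6.1) confines $\gamma$ to a finite set independent of $\delta$. For fixed $(\gamma,j)$, the sets $\{g\in U:d(g^{-1}\gamma g\omega_j,o)\le\delta\}$ decrease, as $\delta\to0$, to $U\cap\Sigma$, where
$$\Sigma=\{g\in G:g^{-1}\gamma g\,\omega_j=o\}.$$
The set $\Sigma$ is a product of Zariski closed subsets of the $G_i$. So it is either null or all of $G$.

Suppose that $\Sigma=G$. Then every commutator $g^{-1}\gamma g\gamma^{-1}$ fixes $o$, and so lies in $Z$. These commutators generate a normal subgroup of $G$. Its projection to each $G_i$ is not Zariski dense, so it is finite by almost simplicity. The centralizer of $\gamma$ therefore has finite index in $G$. Since $G_i$ is Zariski dense in the connected group $\mathbf G_i$, the element $\gamma$ is central. It then acts trivially on $\Omega$, which gives $j=1$. Such a pair causes no failure.

Hence the measure of the failures with $|a|<R_0$ also tends to $0$. ∎

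## 7. Proofs of the theorems

Call $x\in G\times G$ *generic* if all $|W|^2$ points in the support of $xz_0$ lie in $\Omega$. Almost every $x$ is generic.

For generic $x$, these points lie in distinct $W$-orbits. To see this, suppose that $(\xi_1,\xi_1')=go$ and $(\xi_2,\xi_2')=gwo$ both lie in the support. Then so does $(\xi_1,\xi_2')=(gP,gww_0P)$, and this pair is opposite only if $w=1$.

Consequently, for $z=xz_0$ with $x$ generic, there are **distinct** points $\omega_1,\dots,\omega_N\in\Omega$, with $N\ge1$, and signs $\epsilon_j$ such that
$$(\Theta\varphi)(hz)=\sum_{j=1}^N\epsilon_j\,\varphi(h\omega_j)\qquad\text{for all }\varphi\text{ and all }h\in G. \tag{7.1}$$

### A countable family of test functions

Fix a relatively compact open neighbourhood $U=\prod U_i$ of $1$, and a countable dense subset of each $U_i$. Let $\delta$ be a small positive rational number. For $g_i,t_i$ in the chosen subsets, put
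$$\beta_i(\cdot)=\max\big(0,\,1-d(\cdot,o_i)/\delta\big),\qquad
\varphi(\omega)=\prod_{i=1}^m\Big(\beta_i\big((g^{-1}\omega)_i\big)-\beta_i\big((t^{-1}\omega)_i\big)\Big).$$
Let $\mathcal F$ be the countable set of the resulting functions $f=\Theta\varphi$. They are test functions supported in the fixed compact set $Q=\overline UQ_0W$, and they satisfy $\|f\|\le C/\delta$.

Let $V\subset L^2(\Gamma\backslash G)$ be the orthogonal complement of $\sum_iL^2(\Gamma\backslash G)^{G_i}$. It is a Mautner module. The subtracted terms in $\varphi$ are there to ensure the following.

**Lemma 7.1.** *For $f\in\mathcal F$ and $z\in\mathrm{St}$, we have $\lambda_f(z)\in V$.*

*Proof.* Fix $i$ and put $s=g_it_i^{-1}\in G_i$. Since $\Theta$ commutes with $G$, we have $f(\omega)=f'(\omega)-f'(s\omega)$ for some test function $f'$. Let $\psi\in L^2(\Gamma\backslash G)$ be $G_i$-invariant. As $G_i$ is normal, $\psi(\Gamma sh)=\psi(\Gamma h)$ for almost every $h$. Unfolding the sum over $\Gamma$ gives
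$$\langle\lambda_f(z),\psi\rangle=\int_Gf'(hz)\,\psi(\Gamma h)\,dh-\int_Gf'(shz)\,\psi(\Gamma h)\,dh=0 .$$
Both integrals converge absolutely by (5.2). ∎

**Proposition 7.2.** *Let $z=xz_0$ with $x$ generic. Then the functions $\lambda_f(z)$, $f\in\mathcal F$, span an infinite-dimensional space.*

*Proof.* By equivariance we may translate $z$ so that $\omega_1=o$ in (7.1). Take $\eta$ from Proposition 5.2 and put $R=(2/\eta)\log(1/\delta)$. Let $f=\Theta\varphi\in\mathcal F$ have parameter $\delta$. By (5.3) and the bound $\|f\|\le C/\delta$,
$$\lambda_f(z)(\Gamma h)=\sum_{\gamma:\ \ell(\gamma h)\le R}\ \sum_j\epsilon_j\,\varphi(\gamma h\omega_j)+O(\delta). \tag{7.2}$$
The error is uniform in $h$ and in the parameters $g$ and $t$.

*The function is small outside a small set.* The support of $\varphi$ is covered by $2^m$ balls of radius $C\delta$. By (F1) and (F2), for each $j$ the set
$$\{h\in G:\ell(h)\le R,\ \varphi(h\omega_j)\neq0\}$$
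has volume $O(\delta R^r)$. So the double sum in (7.2) vanishes outside a subset of $\Gamma\backslash G$ of volume $O(\delta R^r)$. Thus $\lambda_f(z)\to0$ in measure as $\delta\to0$, however $g$ and $t$ are chosen.

*The function can be made large at a point.* For small $\delta$, choose the parameter $g$ in the open set given by Lemma 6.1 with $M=3/\eta$. Note that $\ell(\gamma g)\le R$ then implies $\ell(\gamma)\le M\log(1/\delta)$.

Let $\mathcal P$ be the set of points $\gamma g\omega_j$ that lie in $Q$ and have $\ell(\gamma g)\le R$. By (F2) it has $O(R^r)$ elements. Choose each parameter $t_i$ so that
$$d(t_i^{-1}p_i,o_i)>\delta\qquad\text{for all }p\in\mathcal P .$$
This is possible for small $\delta$, because the condition is open and, by (F1), excludes a subset of $U_i$ of volume $O(\delta R^r)$.

Now evaluate (7.2) at $h=g$. By the choice of $t$, all subtracted terms in $\varphi$ vanish. By the choice of $g$, only the terms with $j=1$ and $\gamma$ central remain, and each of them equals $\epsilon_1$. The term $\gamma=1$ is among them. Hence
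$$|\lambda_f(z)(\Gamma g)|\ge1-O(\delta).$$

We have found a sequence of functions $\lambda_f(z)$ that tends to $0$ in measure but not uniformly. This cannot happen in a finite-dimensional space of bounded continuous functions, because such a space has only one Hausdorff vector space topology. ∎

### Proof of Theorem A

Orthogonal projection gives a morphism of coefficient modules $\mathrm{pr}:L^\infty(\Gamma\backslash G)\to V$. It induces a continuous map
$$\mathrm{pr}_*:H_b^{2r}(\Gamma;\mathbb R)\to H^{2r}_{cb}(G;V).$$
We claim that the classes $\mathrm{pr}_*[\lambda_f]$, $f\in\mathcal F$, span an infinite-dimensional space.

Suppose instead that the classes of $f_1,\dots,f_k\in\mathcal F$ span it. By Proposition 3.2 and Lemma 7.1, for each $f\in\mathcal F$ there are scalars $c_l$ such that
$$\lambda_f(xz_0)=\sum_{l=1}^kc_l\,\lambda_{f_l}(xz_0)$$
for almost every $x$. Since $\mathcal F$ is countable, some generic $x$ satisfies all these identities at once. This contradicts Proposition 7.2 and proves the claim.

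The target of $\mathrm{pr}_*$ is a normed space by Proposition 3.2, so $\mathrm{pr}_*$ factors through $\overline H_b^{2r}(\Gamma;\mathbb R)$. This Banach space is therefore infinite-dimensional, and so it has dimension at least $2^{\aleph_0}$. Since $\Gamma$ is countable, $H_b^{2r}(\Gamma;\mathbb R)$ has cardinality at most $2^{\aleph_0}$. Both dimensions thus equal $2^{\aleph_0}$.

Finally, $\mathrm{pr}$ kills the constants. By (B2), $\mathrm{pr}_*$ kills the image of restriction, so the cokernel of restriction is infinite-dimensional. ∎

### Proof of Corollary B

The quotient of the Lie group by its maximal compact normal subgroup has the form $G/\text{centre}$, with $G$ as in §1 and all $k_i=\mathbb R$. So, up to finite normal subgroups, $\Gamma$ is a lattice in $G$. Finite normal subgroups change neither $H_b^\bullet(-;\mathbb R)$ nor $H^\bullet(-;\mathbb R)$.

A torsion-free subgroup of finite index in a lattice of $G$ is the fundamental group of an aspherical locally symmetric manifold of finite volume. Such a manifold has the homotopy type of a finite complex. Hence $H^{2r}(\Gamma;\mathbb R)$ is finite-dimensional, and Theorem A gives the result. ∎

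### Proof of Theorem C

(1) The module induced from $\ell^p\Gamma$ is the space $E_p$ of classes of measurable functions $\psi$ on $G$ with
$$\operatorname*{ess\,sup}_{g}\ \sum_{\gamma\in\Gamma}|\psi(\gamma g)|^p<\infty ,$$
on which $G$ acts by right translation. Since $\Gamma$ has finite covolume, inclusion is a morphism of coefficient modules $E_p\to L^p(G)$. By (5.2), every test function $f$ defines an $E_p$-valued symbol $\mu_f(z)(g)=f(gz)$. By (B2), it suffices to show that the images of the classes $[\mu_f]$ in $H^{2r}_{cb}(G;L^p(G))$ span an infinite-dimensional space.

If the image of $[\mu_f]$ is zero, Proposition 3.2 gives $f(gxz_0)=0$ for almost all $(g,x)$. By continuity this holds for all $(g,x)$. Fix a generic $x$. The span then has dimension at least that of
$$\{\,g\mapsto f(gxz_0)\ :\ f\text{ a test function}\,\}\subset L^p(G).$$
This space is nonzero by (7.1), and it is invariant under left translation. Since $G$ is not compact, it is infinite-dimensional.

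(2) By (7.1) and continuity, there is a test function $f$ such that $k_x(h)=f(h^{-1}xz_0)$ is nonzero for all $x$ in a nonempty open set. By (5.2), the functions $k_x$ are uniformly bounded in $L^1(G)$, and they lie in $L^2(G)$. For a unitary representation $\pi$ and a vector $v$, the formula
$$\lambda_{\pi,v}(z)=\int_Gf(h^{-1}z)\,\pi(h)v\,dh$$
therefore defines a symbol, and $\lambda_{\pi,v}(xz_0)=\pi(k_x)v$.

The Plancherel formula reads $\|k_x\|_2^2=\int\|\pi(k_x)\|_{HS}^2\,d\pi$. By Tonelli's theorem, there is a set of $\pi$ of positive Plancherel measure for which $\pi(k_x)\ne0$ on a non-null set of $x$. For each such $\pi$, some vector $v$ in a countable orthonormal basis satisfies $\pi(k_x)v\neq0$ on a non-null set of $x$.

No $G_i$ fixes a nonzero vector of $L^2(G)$, so almost every $\pi$ is a Mautner module. For these $\pi$, Proposition 3.2 gives $[\lambda_{\pi,v}]\neq0$. ∎
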